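\documentclass{amsart}
\usepackage{amsfonts,amsmath,amssymb,a4wide}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{defi}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\newcommand{\M}{\mathcal M}
\newcommand{\C}{\mathcal C}
\newcommand{\T}{\mathcal T}
\newcommand{\CRS}{\operatorname{CRS}}

\title{Nielsen-Thurston classification of braids in linear time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For any fixed braid index, we show that the Nielsen-Thurston type and the canonical reduction system of a braid can be computed in linear time with respect to the length of the input word, on a pointer machine or a random access machine. The same holds in the mapping class group of any fixed orientable surface of finite type, where we also solve the word problem in linear time.
\end{abstract}

\maketitle

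\section{Introduction}

A braid with $n$ strands, regarded as a mapping class of the punctured disk, is periodic, reducible or pseudo-Anosov \cite{FM}. (In this paper ``reducible'' means reducible and not periodic.) Finding out which case occurs is known as the \emph{reducibility problem}. Calvez \cite{Calvez} proved that for fixed $n$ it can be solved in quadratic time with respect to the braid length. Later work gave polynomial bounds for all surfaces, produced the reducing curves, and controlled the dependence on the surface \cite{BellWebb,Baroni}. To our knowledge, no subquadratic bound was known for general $n$. We will prove:

\begin{thm}\label{main}
Fix $n\geqslant 3$ and a finite generating set of $B_n$. There is an algorithm which, given a word of length $L$ representing a braid $x$, decides the Nielsen-Thurston type of $x$ in time $O(L)$. Within the same time it computes a braid $y$ and a family of round curves which is the canonical reduction system of $y^{-1}xy$.
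\end{thm}

The bound is optimal, since every letter must be read: the word $(\sigma_1\sigma_1^{-1})^m$ represents a periodic braid, and inverting any one of its letters yields a reducible braid. Theorem \ref{main} is deduced from a statement about arbitrary surfaces.

\begin{thm}\label{general}
Fix a connected oriented surface $S$ without boundary, of genus $g$ with $p$ punctures, where $3g-3+p\geqslant1$. Fix a finite generating set of its mapping class group. Given a word of length $L$ representing a mapping class $f$, one can in time $O(L)$:
\begin{itemize}
\item[(a)] decide whether $f=1$;
\item[(b)] decide the Nielsen-Thurston type of $f$;
\item[(c)] compute a word $h$, and a multicurve $M$ from a finite list independent of $f$, such that $h(M)$ is the canonical reduction system of $f$.
\end{itemize}
\end{thm}

Part (a), together with the exponent sum, also solves the word problem of $B_n$ in linear time.

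Our algorithms are deterministic and only manipulate linked lists. Time is counted on a pointer machine \cite{Schonhage}, so the bounds also hold on a random access machine with registers of $O(\log L)$ bits. We do not claim them for Turing machines. As in \cite{Calvez}, we prove the existence of one algorithm for each surface. It uses finite tables which we have not computed, and we give no bound on the implied constants.

The method is the following. A mapping class group becomes hyperbolic when the elements supported in certain proper subsurfaces are added to its generators \cite{MM1}. We run Dehn's algorithm for this infinite generating set. Each generator of the new kind is stored as a word in the group of the subsurface, and that word is kept short by the same algorithm, one level down. The main point is that a product of boundedly many generators can be shortened without reading the long words stored in them, except for parts that cancel.

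Section \ref{S:Tools} collects the tools, reviews earlier work and describes the algorithm. Section \ref{S:Proofs} contains the proofs.

\section{The reducibility problem and curve graphs}\label{S:Tools}

\subsection{Reminders on surfaces and curve graphs}

A \emph{surface} $Y$ is obtained from a compact connected oriented surface by removing finitely many interior points. Its complexity $\xi(Y)$ is three times the genus, minus three, plus the number of punctures and boundary circles. We work with the compact annulus and with surfaces having $\xi\geqslant1$. We fix one model of each homeomorphism type, with parametrized boundary circles.

Let $\M(Y)$ be the group of isotopy classes of orientation-preserving homeomorphisms respecting the parametrizations; they may permute the boundary circles. Those which fix every boundary circle form a normal subgroup $\M_0(Y)$ of finite index. Both groups are finitely generated, and both are the usual mapping class group when $Y$ has no boundary. They act on the left.

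Suppose that $\xi(Y)\geqslant1$. A \emph{curve} is an isotopy class of simple closed curves which are not null-homotopic and not parallel to a puncture or to the boundary. A \emph{multicurve} is a set of disjoint curves. The curve graph $\C(Y)$ has the curves as vertices. Two of them are adjacent if they are disjoint or, when $\xi(Y)=1$, if they intersect minimally (once or twice). Its metric is written $d$.

A \emph{domain} of $Y$ is the isotopy class of one of the following: an annulus about a curve; an annulus parallel to a boundary circle, which is called \emph{peripheral}; a component with $\xi\geqslant1$ of $Y$ cut along a non-empty multicurve. For a domain $D$, let $\partial D$ be the multicurve formed by those boundary circles of $D$ that are curves of $Y$. It is empty only if $D$ is peripheral. A curve \emph{misses} $D$ if it can be isotoped off $D$, and \emph{cuts} $D$ otherwise. A set of curves cuts $D$ if one of its members does.

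We write $D'\subset D$ if $D'$ can be isotoped into $D$, and then call the two domains \emph{nested}. This includes equality, and also the case where $D'$ is an annulus about a boundary circle of $D$. Two domains are \emph{disjoint} if they have disjoint representatives. If $D$ and $D'$ are nested, then $\partial D\cup\partial D'$ is a multicurve. If they are neither nested nor disjoint, then $\partial D'$ cuts $D$.

An \emph{embedding} $\varphi\colon Z\to Y$ is an isotopy class of orientation-preserving homeomorphisms from a model $Z$ onto a domain $D$. Note that $\xi(Z)<\xi(Y)$. There are finitely many $\M(Y)$-orbits of embeddings. Extension by the identity gives a homomorphism $\varphi_*\colon\M_0(Z)\to\M_0(Y)$, and $(g\varphi)_*(b)=g\varphi_*(b)g^{-1}$. The elements of its image are said to be \emph{supported in} $D$. They fix the curves missing $D$, preserve the domains disjoint from $D$, and commute with the elements supported in such domains.

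To each non-peripheral domain $V$, Masur and Minsky \cite{MM2} attach a graph $\C(V)$ and a projection $\pi_V$. The projection sends each curve cutting $V$ to a non-empty subset of $\C(V)$, and the other curves to the empty set. For sets of curves $A,B$ which both cut $V$, let $d_V(A,B)$ be the diameter of $\pi_V(A)\cup\pi_V(B)$. This satisfies the triangle inequality, and $d_{gV}(gA,gB)=d_V(A,B)$. The following facts are in \cite[Theorem 1.1, Proposition 4.6]{MM1} and \cite[Section 2, Theorem 3.1]{MM2}; in complexity one, (1) and (4) are classical properties of the Farey graph.

\begin{thm}\label{MM}
Let $\xi(Y)\geqslant1$, and let $V$ range over the non-peripheral domains of $Y$.
\begin{itemize}
\item[(1)] The graph $\C(Y)$ is connected and Gromov hyperbolic.
\item[(2)] If the curves $\alpha,\beta$ cut $V$, then $d_V(\alpha,\beta)$ is bounded in terms of their intersection number, independently of $V$.
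\item[(3)] If all vertices of a geodesic from $\alpha$ to $\beta$ in $\C(Y)$ cut $V$, then $d_V(\alpha,\beta)$ is bounded by a constant depending only on $Y$.
\item[(4)] There is $\varepsilon=\varepsilon(Y)>0$ with the following property. Suppose that $g$ preserves $V$ and is pseudo-Anosov on it, or that $V$ is an annulus and $g$ is a multitwist with non-zero exponent at the core of $V$. Then $d_V(A,g^jA)\geqslant\varepsilon|j|$ for all $j$ and all $A$ cutting $V$.
\end{itemize}
\end{thm}

By (2), a finite set of curves and all its translates have uniformly bounded projections to all domains. We will use this without further mention.

\begin{thm}{\rm(\cite{CDP}, Chapter 3).}\label{hyp}
Let $X$ be a hyperbolic graph.
\begin{itemize}
\item[(1)] For each $C\geqslant1$ there are $k$ and $\lambda$ as follows. Let $(x_i)$ be a sequence of vertices with consecutive terms at distance at most $1$. If $|i-j|\leqslant C(d_X(x_i,x_j)+1)$ whenever $|i-j|\leqslant k$, then $|i-j|\leqslant\lambda(d_X(x_i,x_j)+1)$ for all $i,j$.
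\item[(2)] The Hausdorff distance between a quasi-geodesic and a geodesic with the same endpoints is bounded in terms of $X$ and the quasi-geodesic constants.
\end{itemize}
\end{thm}

Now let $S$ have no boundary and let $f\in\M(S)$. A curve is \emph{periodic} for $f$ if a non-zero power of $f$ fixes it. The \emph{canonical reduction system} $\CRS(f)$ consists of the periodic curves which cross no periodic curve. The class $f$ is pseudo-Anosov exactly when it has no periodic curve.

\begin{thm}{\rm\cite{BLM,Ivanov}.}\label{NT}
The multicurve $\CRS(f)$ is non-empty exactly when $f$ is reducible. There is $N_0=N_0(S)\geqslant1$ such that, for every $f$, the power $f^{N_0}$ fixes each curve of $\CRS(f)$ and each component of its complement, and induces on each component the identity or a pseudo-Anosov class. If it induces the identity on all components, then $f^{N_0}$ is a multitwist along $\CRS(f)$.
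\end{thm}

\subsection{Previous works}

The classification can be carried out with train tracks \cite{BH} or, for braids, with Garside theory \cite{BGN,GMWiest}. The quadratic algorithm of Calvez \cite{Calvez} combines the latter approach with the linear bound on conjugators from \cite{MM2}. It does not always find a reducing curve.

For a fixed surface, Bell and Webb \cite{BellWebb} compute the type and the canonical reduction system in polynomial time, using geodesics of the curve graph. They report an independent solution by Margalit, Strenner and Yurtta\c{s}. These three authors and Taylor \cite{MSTY} compute the stretch factor and the foliations of a pseudo-Anosov class in quadratic time. Baroni \cite{Baroni} decides the type in time polynomial in both $L$ and $\xi(S)$. For the word problem alone, Bell and Schleimer \cite{BellSchleimer} obtained the bound $O(L\log^3L)$ on a multitape Turing machine, with constants polynomial in $\xi(S)$. All these algorithms compute with integer coordinates of curves, whereas ours does not.

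Several ideas below have known origins. Dehn's algorithm runs in linear time \cite{DA}, and Farb \cite{Farb} adapted it to coned-off Cayley graphs of relatively hyperbolic groups. His bounded coset penetration property is not available here, and Lemma \ref{key} takes its place. The proof of that lemma follows the idea that elements with large translation on non-nested subsurfaces leave large projections in their product, in a definite order. This is how Clay, Leininger and Mangahas \cite{CLM} study right-angled Artin subgroups, and the order goes back to \cite{MM2}. Proposition \ref{passing} is an analogue of the Large Link Lemma \cite[Lemma 6.2]{MM2}. Theorem \ref{MM}(3) is also a tool in the classification algorithms of \cite{BellWebb}.

\subsection{Our algorithm}

For each model $Y$ we fix a finite symmetric generating set $A_Y$ of $\M(Y)$, and a set $R_Y\ni1$ of coset representatives for $\M_0(Y)$. If $\xi(Y)\geqslant1$, we also fix a finite set $\Phi_Y$ of representatives of the orbits of embeddings into $Y$, a finite set of curves $\mu=\mu_Y$ which cuts every non-peripheral domain, and a base curve $c\in\mu$. The finite set of \emph{test curves} is defined by induction on $\xi$:
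$$\T_Y=\mu_Y\ \cup\bigcup_{(\varphi\colon Z\to Y)\in\Phi_Y}\Big(\partial\varphi(Z)\ \cup\ \{\varphi(r\gamma):r\in R_Z,\ \gamma\in\T_Z\}\Big).$$
For the annulus, $\Phi_Y$ and $\T_Y$ are empty.

Let $|\cdot|$ be the word length on $\M(Y)$ for the generating set made of $A_Y$ and of all the subgroups $\varphi_*\M_0(Z)$ with $\varphi\in\Phi_Y$. Let $X_Y$ be the corresponding Cayley graph. The next lemma is a variant of \cite[Theorem 1.3]{MM1}.

\begin{lem}\label{qi}
The graph $X_Y$ is hyperbolic. If $\xi(Y)\geqslant1$, the map $g\mapsto gc$ is a quasi-isometry from $X_Y$ to $\C(Y)$.
\end{lem}

Our data structure involves positive integers $C_Y,k_Y,\omega_Y$, to be chosen in Section \ref{S:Proofs}. It is defined by induction on $\xi(Y)$.

\begin{defi}
A \emph{block} is a pair $(\varphi,w)$, where $\varphi\colon Z\to Y$ is an embedding and $w$ is a taut $Z$-word whose value $\overline w$ lies in $\M_0(Z)$. Its \emph{domain} is $\varphi(Z)$ and its \emph{value} is $\varphi_*(\overline w)$.

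A \emph{$Y$-word} $v$ is a finite sequence of \emph{letters}, each of which is an element of $A_Y$ or a block $(\varphi,w)$ with $\varphi\in\Phi_Y$. Its value $\overline v$ is the product of the values of its letters, and $\ell(v)$ is the number of its letters. It is \emph{slack} if
$$C_Y(|\overline v|+1)<\ell(v)\leqslant k_Y,$$
and \emph{taut} if it has no slack subword. Its \emph{inner weight} $\iota(v)$ is the sum of $\|w\|$ over its blocks $(\varphi,w)$, and its \emph{weight} is $\|v\|=\omega_Y\ell(v)+\iota(v)$.
\end{defi}

Subwords always consist of consecutive letters. A word is stored as a doubly linked list, and a block holds a pointer to the list of its word. Thus moving a block or concatenating two words takes constant time. Our procedures consume their input rather than copy it. The first of them shortens words having few letters.

\begin{prop}\label{shorten}
For a suitable $C_Y$ and for every $k$, there are an integer $K=K(Y,k)$ and a procedure {\sc Shorten} as follows. Given a $Y$-word $v$ with $\ell(v)\leqslant k$ and with value $u$, it returns a $Y$-word $v'$ with the same value such that
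$$\ell(v')\leqslant C_Y(|u|+1)\qquad\text{and}\qquad\iota(v')<\iota(v)+K,$$
in time $O(K+\iota(v)-\iota(v'))$. It also determines which test curves are fixed by $u$ and, if $Y$ has no boundary, whether $u=1$. If $u$ fixes a test curve $\alpha$, then in additional time $O(1+\iota(v))$ it can write $u$ as a word in a fixed finite generating set of the stabilizer of $\alpha$.
\end{prop}

It is essential that $C_Y$ does not depend on $k$. The second procedure is our form of Dehn's algorithm.

\begin{prop}\label{tighten}
For suitable $k_Y$ and $\omega_Y$ the following hold.
\begin{itemize}
\item[(1)] There is $\lambda_Y$ such that $\ell(v)\leqslant\lambda_Y(|\overline v|+1)$ for every subword $v$ of a taut $Y$-word.
\item[(2)] There is a procedure {\sc Tighten} whose input is a $Y$-word $w$ with a list of $\nu$ \emph{marked} letters, such that each slack subword contains a marked letter. It returns a taut word $w'$ with the same value and with $\|w'\|\leqslant\|w\|$, in time $O(1+\nu+\|w\|-\|w'\|)$.
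\end{itemize}
\end{prop}

A $Y$-word $w$ can be turned into a word in $A_Y$, its \emph{expansion}, by treating each block $(\varphi,w')$ as follows. Expand $w'$ recursively into a word $z_1\cdots z_s$ in $A_Z$. Let $r_i\in R_Z$ represent the coset of $z_1\cdots z_i$, so that $r_0=r_s=1$. Then replace each $z_i$ by a fixed word in $A_Y$ for $\varphi_*(r_{i-1}z_ir_i^{-1})$. The expansion has length $O(\|w\|)$ and is computed in time $O(1+\|w\|)$. The next result says that it passes by every domain with a large projection.

\begin{prop}\label{passing}
Let $\xi(Y)\geqslant1$. There is a constant $Q_Y$ as follows. Let $w$ be a taut $Y$-word and let $V$ be a non-peripheral domain with $d_V(\mu,\overline w\mu)>Q_Y$. Then $h\alpha\in\partial V$ for some test curve $\alpha$ and some prefix $h$ of the expansion of $w$.
\end{prop}

Let $S$ be as in Theorem \ref{general}. Put $N=N_0N_1$, where $N_1$ is an integer with $\varepsilon N_1>Q_S$. By Lemma \ref{qi} and Proposition \ref{tighten}(1), there is $\ell_0$ such that a taut $S$-word whose value fixes a test curve has at most $\ell_0$ letters. In the algorithm below, {\sc Shorten} is used with $k=\ell_0$. The input is a word for $f$, which we may assume to be written in $A_S$.

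\begin{itemize}
\item[1.] Write down $f^N$, mark all letters and apply {\sc Tighten}, obtaining $w$. If $\ell(w)\leqslant\ell_0$, apply {\sc Shorten} to a copy of $w$. If this shows that $f^N=1$, answer ``periodic''.
\item[2.] Compute the expansion $y_1\cdots y_{L'}$ of $w$, and put $h_j=y_1\cdots y_j$. For $j=0,\ldots,L'$ maintain a taut word for $u_j=h_j^{-1}f^Nh_j$, starting with $w$, as follows.
\begin{itemize}
\item[(a)] If $j\geqslant1$, add the marked letters $y_j^{-1}$ and $y_j$ at the two ends and apply {\sc Tighten}.
\item[(b)] If the word has at most $\ell_0$ letters, apply {\sc Shorten} to it. If $u_j$ fixes a test curve, answer ``reducible''. If not, mark all letters of the shortened word and apply {\sc Tighten}.
\end{itemize}
\item[3.] If no answer has been given, answer ``pseudo-Anosov''.
\end{itemize}

\section{Proofs of our results}\label{S:Proofs}

The \emph{pieces} of a curve $\delta$ are the annulus about $\delta$, the peripheral annuli, and the components with $\xi\geqslant1$ of $Y$ cut along $\delta$. They are pairwise disjoint, and every domain missed by $\delta$ is contained in one of them.

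\begin{proof}[Proof of Lemma \ref{qi}]
The group of the annulus is virtually cyclic, so assume that $\xi(Y)\geqslant1$. Each of the finitely many subgroups $\varphi_*\M_0(Z)$ fixes a curve. Hence all generators move $c$ a bounded distance.

Conversely, consider the elements which fix a curve $\delta$, its two sides, every puncture and every boundary circle. Each of them is a product of elements supported in the pieces of $\delta$, one for each piece, because a complementary component with $\xi=0$ only contributes twists about its boundary. Each factor lies in a fixed conjugate of one of the subgroups $\varphi_*\M_0(Z)$. The elements considered form a subgroup of finite index in the stabilizer of $\delta$, so this stabilizer is bounded in $X_Y$. As $\C(Y)$ has finitely many orbits of vertices and edges, following a geodesic from $c$ to $gc$ gives $|g|=O(d(c,gc)+1)$. So the map is a quasi-isometry, and Theorem \ref{MM}(1) applies.
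\end{proof}

\begin{lem}\label{displacement}
For each domain $D$ there is a constant bounding $d_V(\mu,b\mu)$, for all $b$ supported in $D$ and all non-peripheral domains $V\not\subset D$.
\end{lem}

\begin{proof}
There is a finite set $F$ of curves missing $D$ which cuts all such $V$. If $D$ is peripheral, take $F=\mu$. Otherwise take $\partial D$ together with a finite filling set in each component of $Y\setminus D$ having $\xi\geqslant1$. Since $bF=F$, we get $d_V(\mu,b\mu)\leqslant d_V(\mu,F)+d_V(bF,b\mu)$, and both terms are bounded.
\end{proof}

We prove Propositions \ref{shorten} and \ref{tighten} together, by induction on $\xi(Y)$. So we assume both for all models of smaller complexity. Until the proof of Proposition \ref{shorten} we suppose that $\xi(Y)\geqslant1$.

An \emph{expression} is a formal product
$$(\varphi_1,w_1)\cdots(\varphi_m,w_m)\,t$$
of blocks with arbitrary embeddings $\varphi_i\colon Z_i\to Y$, followed by an element $t\in\M(Y)$. Its inner weight is $\sum\|w_i\|$. Its \emph{shape} is $\Sigma=(\varphi_1,\ldots,\varphi_m;t)$, which forgets the words $w_i$. We write $D_i$ and $b_i$ for the domain and the value of the $i$th block, and we put
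$$p_i=b_1\cdots b_i,\qquad W_i=p_{i-1}D_i=p_iD_i,\qquad u=p_mt.$$
So $u$ is the value of the expression. Exchanging two adjacent blocks with disjoint domains changes neither $u$ nor the domain $W_i$ attached to any block.

\begin{defi}
A shape is \emph{mergeable} if there are $i<j$ such that $D_i$ and $D_j$ are nested and the smaller of them is disjoint from $D_l$ for all $i<l<j$.

Let $\alpha$ be a curve. An \emph{$\alpha$-route of length $e$} for a shape consists of:
\begin{itemize}
\item a reordering of the blocks, by successive exchanges of adjacent blocks with disjoint domains;
\item a division of the reordered sequence into consecutive, possibly empty, groups numbered $0,\ldots,e$;
\item an edge path $\alpha=\delta_0,\ldots,\delta_e=t\alpha$ in $\C(Y)$, such that $\delta_j$ misses the domains $D_i$ of the blocks of the $j$th group.
\end{itemize}
\end{defi}

The following lemma is the heart of the paper. It says that when the words $w_i$ are long and nothing can be merged, a short path from $\alpha$ to $u\alpha$ can be read from the shape alone.

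\begin{lem}\label{key}
Let $\Sigma$ be a shape which is not mergeable, let $\alpha$ be a curve and let $e_0\geqslant0$. There is $\Theta$ with the following property. If an expression of shape $\Sigma$ satisfies $\ell(w_i)\geqslant\Theta$ for all $i$, and if $e=d(\alpha,u\alpha)$ is at most $e_0$, then $\Sigma$ has an $\alpha$-route of length $e$.
\end{lem}

\begin{proof}
For non-peripheral $W_l$, write $A\approx_l B$ when $d_{W_l}(A,B)$ has a bound depending only on $\Sigma$, $\alpha$ and $e_0$. Finitely many such bounds occur below.

The quantity $d_{W_l}(p_{l-1}\mu,p_l\mu)=d_{D_l}(\mu,b_l\mu)$ tends to infinity with $\ell(w_l)$. Indeed, $w_l$ is taut, so $|\overline{w_l}|$ tends to infinity by Proposition \ref{tighten}(1) for $Z_l$. We then apply Lemma \ref{qi} to $Z_l$ or, if $Z_l$ is the annulus, Theorem \ref{MM}(4). Hence we can choose $\Theta$ so large that each conclusion of the form
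\begin{equation}\label{absurd}
p_{l-1}\mu\approx_l p_l\mu
\end{equation}
reached below is a contradiction. On the other hand, Lemma \ref{displacement} gives
\begin{equation}\label{other}
p_{s-1}\mu\approx_l p_s\mu\qquad\text{if } W_l\not\subset W_s.
\end{equation}
Since $\partial W_s=p_{s-1}\partial D_s=p_s\partial D_s$, we also have
\begin{equation}\label{boundary}
p_{s-1}\mu\approx_l\partial W_s\approx_l p_s\mu\qquad\text{if }\partial W_s\text{ cuts }W_l.
\end{equation}

\emph{Step 1: no two of the $W_i$ are nested.} Otherwise, choose a nested pair $W_i,W_j$ with $i<j$ and $j-i$ minimal. Let $V$ be the smaller of the two.

We claim that $V$ is disjoint from $W_l$ whenever $i<l<j$. By minimality, $W_l$ is not nested with any $W_s$ for $i\leqslant s\leqslant j$ and $s\neq l$. If $W_l$ is not disjoint from $V$, then it is disjoint from neither $W_i$ nor $W_j$, so it is cut by both $\partial W_i$ and $\partial W_j$. The union of these two is a multicurve. Thus \eqref{other} and \eqref{boundary} give
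$$p_{l-1}\mu\approx_l p_i\mu\approx_l\partial W_i\approx_l\partial W_j\approx_l p_{j-1}\mu\approx_l p_l\mu,$$
which is \eqref{absurd}. This proves the claim.

Suppose that $V=W_j=p_{j-1}D_j$. If $j-1>i$, then $V$ is disjoint from $W_{j-1}=p_{j-1}D_{j-1}$. So $D_j$ is disjoint from $D_{j-1}$, it is preserved by $b_{j-1}$, and $V=p_{j-2}D_j$. Repeating this, we find that $D_j$ is disjoint from all $D_l$ with $i<l<j$, and that $V=p_iD_j$. As $V\subset W_i=p_iD_i$, we get $D_j\subset D_i$.

If instead $V=W_i=p_iD_i$, the same argument run forwards shows that $D_i$ is disjoint from all these $D_l$ and that $V=p_{j-1}D_i$, whence $D_i\subset D_j$. In both cases $\Sigma$ is mergeable, contrary to the hypothesis.

\emph{Step 2: placing the $W_i$ along a geodesic.} By Step 1, \eqref{other} holds for all $s\neq l$. Since $u\alpha=p_mt\alpha$, we obtain for each non-peripheral $W_l$
\begin{equation}\label{ends}
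\alpha\approx_l p_s\mu\quad(0\leqslant s<l),\qquad\qquad u\alpha\approx_l p_s\mu\quad(l\leqslant s\leqslant m).
\end{equation}
Let $\alpha=\gamma_0,\ldots,\gamma_e=u\alpha$ be a geodesic. If $\gamma_0,\ldots,\gamma_j$ all cut $W_l$, then $\gamma_j\approx_l\alpha$ by Theorem \ref{MM}(2), because $j\leqslant e_0$. For $j=e$, this and \eqref{ends} would give \eqref{absurd}. So some $\gamma_j$ misses $W_l$; let $j(l)$ be the least such $j$. For peripheral $W_l$, which every curve misses, put $j(l)=0$.

We claim that if $l<s$ and $j(l)>j(s)$, then $W_l$ and $W_s$ are disjoint. If they are not, then $\partial W_s$ cuts $W_l$, by Step 1. The curves $\gamma_0,\ldots,\gamma_{j(s)}$ all cut $W_l$, and the last of them is disjoint from $\partial W_s$. Hence
$$p_{l-1}\mu\approx_l\alpha\approx_l\gamma_{j(s)}\approx_l\partial W_s\approx_l p_s\mu\approx_l p_l\mu,$$
which is \eqref{absurd} again.

\emph{Step 3: the route.} Sort the blocks according to $j(\cdot)$, by exchanging adjacent blocks which are in the wrong order. By Step 2, the domains $W$ attached to two such blocks are disjoint. As the blocks are adjacent, their domains $D$ are disjoint too. So the exchanges are allowed.

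Let the $j$th group consist of the blocks with $j(l)=j$, and let $q_j$ be the product of their values. Then $u=q_0\cdots q_et$. Put $\delta_j=(q_0\cdots q_{j-1})^{-1}\gamma_j$. The curve $\gamma_j$ misses $W_l$ for every block of the $j$th group. So $\delta_j$ misses the domain of the first block of the group, and is fixed by its value. Therefore it misses the domain of the second block, and so on. In particular $q_j\delta_j=\delta_j$.

It follows that $q_0\cdots q_j$ maps $(\delta_j,\delta_{j+1})$ to $(\gamma_j,\gamma_{j+1})$, so the $\delta_j$ form an edge path. Finally $\delta_0=\alpha$ and $\delta_e=(q_0\cdots q_e)^{-1}u\alpha=t\alpha$.
\end{proof}

Every shape has a $c$-route: choose a curve missing each $D_i$, and take a path from $c$ to $tc$ which visits these curves in order. For each non-mergeable shape $\Sigma$ we fix a $c$-route of minimal length $e(\Sigma)$. We also fix a number $\Theta(\Sigma)$ for which Lemma \ref{key} holds with $e_0=e(\Sigma)$ and with every $\alpha\in\T_Y$.

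An expression is \emph{terminal} if its shape $\Sigma$ is not mergeable and $\ell(w_i)\geqslant\Theta(\Sigma)$ for all $i$. A terminal expression has the following three properties.
\begin{itemize}
\item[(T1)] We have $e(\Sigma)\leqslant d(c,uc)$. Otherwise Lemma \ref{key} would provide a shorter $c$-route.
\item[(T2)] The element $u$ fixes a test curve $\alpha$ if and only if $t\alpha=\alpha$ and $\alpha$ misses every $D_i$. The ``if'' part is clear, and the converse is Lemma \ref{key} with $e=0$.
\item[(T3)] If $Y$ has no boundary, then $u=1$ if and only if $m=0$ and $t=1$. This follows from (T2), because every domain is then cut by $\mu\subset\T_Y$.
\end{itemize}

\begin{proof}[Proof of Proposition \ref{shorten}]
For the annulus there are finitely many words with at most $k$ letters. We take $C_Y=1$ and look up a geodesic word in a table.

Now let $\xi(Y)\geqslant1$. The rule $g\cdot(\varphi,w)=(g\varphi,w)\cdot g$ moves group elements to the right without touching the words $w$. It turns $v$ into an expression, and only finitely many shapes arise in this way from words with at most $k$ letters. We will use two operations which preserve the value.

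\emph{Absorbing.} Let $(\varphi,w)$ and $(\varphi',w')$ be adjacent blocks with $\varphi'(Z')\subset\varphi(Z)$. If the two domains are equal, then $\varphi'=\varphi a$ for some $a\in\M(Z)$, and we put $z=a\,w'a^{-1}$. Otherwise $\varphi'=\varphi a\psi$ for some $a\in\M(Z)$ and $\psi\in\Phi_Z$, and we put $z=a\,(\psi,w')\,a^{-1}$. In both cases $a$ is spelled by a fixed word in $A_Z$. (This is where we need $\M(Z)$ to permute boundary circles.)

The $Z$-word $z$ has its value in $\M_0(Z)$, and $\varphi_*(\overline z)=\varphi'_*(\overline{w'})$. Form $wz$ or $zw$, according to the order of the two blocks. Mark the new letters and, in the first case, the two end letters of $w'$. Since $w$ and $w'$ are taut, every slack subword contains one of these boundedly many marks. Apply {\sc Tighten} in $Z$, obtaining $w''$, and replace the two blocks by $(\varphi,w'')$.

\emph{Opening.} Write the word $w_i$ as an expression $(\psi_1,w'_1)\cdots(\psi_s,w'_s)\,t'$ over $Z_i$. Then $t'\in\M_0(Z_i)$. Replace the $i$th block by $(\varphi_i\psi_1,w'_1)\cdots(\varphi_i\psi_s,w'_s)\,\varphi_{i*}(t')$, and move the last factor to the right.

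\emph{Reaching a terminal expression.} If the current shape $\Sigma$ is mergeable, take a pair $i<j$ as in the definition, move the block with the smaller domain next to the other, and absorb it. If $\Sigma$ is not mergeable and $\ell(w_i)<\Theta(\Sigma)$ for some $i$, open the $i$th block. The latter condition is tested by reading at most $\Theta(\Sigma)$ letters of each $w_i$. Repeat until the expression is terminal.

Each step deletes one member of the multiset $\{\xi(Z_1),\ldots,\xi(Z_m)\}$, or replaces it by finitely many smaller ones. So there is no infinite sequence of steps. Moreover each shape has only finitely many possible successors. Indeed, the shape produced by an opening depends only on $\Sigma$, on $i$, and on a sequence of fewer than $\Theta(\Sigma)$ symbols from $A_{Z_i}\cup\Phi_{Z_i}$.

By K\"onig's lemma, the number of steps is bounded in terms of $Y$ and $k$, and only finitely many shapes ever occur. These shapes and all choices attached to them are stored in a finite table. Thus the process takes bounded time, apart from the calls to {\sc Tighten}.

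By (T2) and (T3), the terminal shape tells us which test curves $u$ fixes and, if $Y$ has no boundary, whether $u=1$. If $u$ fixes $\alpha\in\T_Y$, then $t$ and all the groups $\varphi_{i*}\M_0(Z_i)$ fix $\alpha$. Expanding the $w_i$ and rewriting them in generators of $\M_0(Z_i)$, as in the definition of the expansion, then gives the required word in the stabilizer.

\emph{Forming $v'$.} Take the fixed $c$-route $\delta_0,\ldots,\delta_e$ of the terminal shape, where $e=e(\Sigma)$, and write $u=q_0\cdots q_et$ accordingly. Fix once and for all a finite set of representatives for the orbits of curves. Write $\delta_j=a_jc_j$, with $c_j$ in this set and with $a_j\in\M(Y)$ depending only on $\Sigma$. Then
$$u=a_0\cdot(a_0^{-1}q_0a_0)\cdot(a_0^{-1}a_1)\cdot(a_1^{-1}q_1a_1)\cdots(a_e^{-1}q_ea_e)\cdot(a_e^{-1}t).$$
We spell each factor with a number of letters bounded in terms of $Y$ alone.

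The elements $a_0$, $a_j^{-1}a_{j+1}$ and $a_e^{-1}t$ move $c$ by a distance bounded in terms of $Y$. By Lemma \ref{qi} they are values of $Y$-words with boundedly many letters. We store such words in the table.

The element $a_j^{-1}q_ja_j$ is a product of blocks $(a_j^{-1}\varphi_i,w_i)$ whose domains are missed by $c_j$. Assign each of these blocks to a piece of $c_j$ containing its domain. Blocks assigned to different pieces commute, so we may gather the blocks piece by piece. Each piece is the domain of an embedding $g\varphi$, where $\varphi\in\Phi_Y$ and $g$ lies in a finite set depending only on $Y$. Start from the block with embedding $g\varphi$ and empty word, and absorb into it all blocks assigned to the piece. Spell the result $(g\varphi,w)$ as $g\,(\varphi,w)\,g^{-1}$.

We obtain a word $v'$ with $\ell(v')\leqslant C'(e+1)$, where $C'$ depends only on $Y$. By (T1) and Lemma \ref{qi}, $\ell(v')\leqslant C_Y(|u|+1)$ for a constant $C_Y$ independent of $k$.

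\emph{Weight and time.} An opening does not increase the inner weight. An absorption increases it by a bounded amount before its call to {\sc Tighten}, and inserting a word from the table also increases it by a bounded amount. As there are boundedly many operations, all increases add up to less than some $K=K(Y,k)$. Each call to {\sc Tighten} takes time $O(1+\eta)$, where $\eta$ is the weight it removes. The sum of these $\eta$ is less than $K+\iota(v)-\iota(v')$, which gives the stated running time.
\end{proof}

Note that $k_Y$ and $\omega_Y$ play no role in this proof, so we are still free to choose them.

\begin{proof}[Proof of Proposition \ref{tighten}]
Let $k_Y$ and $\lambda_Y$ be given by Theorem \ref{hyp}(1) for $X_Y$ and $C_Y$. This proves (1).

From now on use {\sc Shorten} with $k=k_Y$, and put $\omega_Y=K(Y,k_Y)$. Suppose that {\sc Shorten} turns $v$ into $v'$. If $v$ is slack, then $\ell(v')<\ell(v)$, and so $\|v'\|<\|v\|$ by the choice of $\omega_Y$. In all cases $\ell(v)$ and $\ell(v')$ are bounded, so the call takes time
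\begin{equation}\label{cost}
O\big(1+\max\{0,\|v\|-\|v'\|\}\big).
\end{equation}

A \emph{trial} on a subword $v$ with $\ell(v)\leqslant k_Y$ consists in running {\sc Shorten} on $v$, while recording every change made to the memory. If $\|v'\|<\|v\|$, the trial \emph{succeeds}: we replace $v$ by $v'$, discard the marks of $v$, and mark the letters of $v'$ and the neighbouring letter on each side. Otherwise the trial \emph{fails}, and we undo the recorded changes. Recording and undoing cost a constant factor. Hence, by \eqref{cost}, a failed trial takes bounded time, and a successful one takes time at most proportional to the weight it removes.

The procedure {\sc Tighten} repeats the following round as long as a marked letter remains. Pick one, and make trials on the boundedly many subwords of at most $k_Y$ letters which contain it, until a trial succeeds. If all of them fail, then the letter lies in no slack subword, and we unmark it.

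After each round, every slack subword still contains a marked letter. So the final word $w'$ is taut. Weights are non-negative integers, so there are at most $\|w\|-\|w'\|$ successful trials. Each of them creates boundedly many marks. Therefore there are $O(\nu+\|w\|-\|w'\|)$ rounds, and the total time is as stated.
\end{proof}

This completes the induction. We next show that reducing curves can be found along an expansion.

\begin{proof}[Proof of Proposition \ref{passing}]
We use induction on $\xi(Y)$. All bounds in this proof depend only on $Y$. Let $g_0,\ldots,g_s$ be the values of the prefixes of $w$. By Proposition \ref{tighten}(1) and Lemma \ref{qi}, the curves $g_ic$ form a quasi-geodesic with uniform constants. Let the integer $\rho$ be a bound as in Theorem \ref{hyp}(2) for such quasi-geodesics.

Fix $\beta\in\partial V$, and call an index $i$ \emph{near} if $d(g_ic,\beta)\leqslant\rho+1$. There are boundedly many near indices, so the other indices form boundedly many intervals. For such an interval $[i,i']$, a geodesic from $g_ic$ to $g_{i'}c$ stays at distance at least $2$ from $\beta$. Thus all its vertices cross $\beta$, and hence cut $V$. By Theorem \ref{MM}(3), $d_V(g_i\mu,g_{i'}\mu)$ is bounded.

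Consequently $d_V(\mu,\overline w\mu)$ is at most a constant plus the sum of boundedly many terms $d_V(g_{i-1}\mu,g_i\mu)$. Such a term is bounded if the $i$th letter lies in $A_Y$. By Lemma \ref{displacement}, it is also bounded if that letter is a block with domain $D$ and $V\not\subset g_{i-1}D$. So for any given $Q'$, a large enough $Q_Y$ guarantees a block $(\varphi,w')$ of $w$, with value $b$ and preceded by a prefix of value $g$, such that
$$V\subset g\varphi(Z)\qquad\text{and}\qquad d_V(g\mu,gb\mu)>Q'.$$

If $V$ equals $g\varphi(Z)$, or is an annulus about one of its boundary circles, then $\beta\in g\,\partial\varphi(Z)$ and we take $h=g$.

Otherwise $\xi(Z)\geqslant1$ and $V=g\varphi(V')$ for a non-peripheral domain $V'$ of $Z$. Since $\mu\cup\varphi(\mu_Z)$ is a fixed finite set, $d_{V'}(\mu_Z,\overline{w'}\mu_Z)$ differs from $d_V(g\mu,gb\mu)$ by a bounded amount. We choose $Q'$ so large that the former exceeds $Q_Z$, for every $\varphi\in\Phi_Y$. By induction, $h'\gamma\in\partial V'$ for some $\gamma\in\T_Z$ and some prefix $h'$ of the expansion of $w'$. Write $h'=h_0r$ with $h_0\in\M_0(Z)$ and $r\in R_Z$. By construction, $h=g\varphi_*(h_0)$ is a prefix of the expansion of $w$. The curve $\alpha=\varphi(r\gamma)$ lies in $\T_Y$, and $h\alpha=g\varphi(h'\gamma)\in\partial V$.
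\end{proof}

\begin{proof}[Proof of Theorem \ref{general}]
(a) A word of length $L$ in $A_S$ has weight $\omega_SL$, so {\sc Tighten} makes it taut in time $O(L)$. If the result has more than $\ell_0$ letters, then $f\neq1$. Otherwise {\sc Shorten} decides the question in time $O(L)$.

(b) We first check that the algorithm of Section \ref{S:Tools} is correct. By Theorem \ref{NT}, $f$ is periodic if and only if $f^N=1$, and Step 1 decides this as in (a). If $f$ is pseudo-Anosov, then no $u_j$ fixes a curve and we reach Step 3.

Suppose that $f$ is reducible. By Theorem \ref{NT}, either $f^{N_0}$ is pseudo-Anosov on a component of the complement of $\CRS(f)$, or it is a non-trivial multitwist along $\CRS(f)$. In both cases Theorem \ref{MM}(4) gives a domain $V$ with
$$\partial V\subset\CRS(f)\qquad\text{and}\qquad d_V(\mu,f^N\mu)\geqslant\varepsilon N_1>Q_S.$$
By Proposition \ref{passing}, $h_j\alpha\in\partial V$ for some $j$ and some test curve $\alpha$. Then $u_j$ fixes $\alpha$. So its taut word has at most $\ell_0$ letters, and Step 2(b) detects this, unless the answer ``reducible'' was given earlier.

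As for the running time, Step 1 takes time $O(L)$, and both $\|w\|$ and $L'$ are $O(L)$. Each iteration of Step 2 makes boundedly many calls to our two procedures and adds a bounded amount of weight to the current word. Its cost is bounded by a constant, plus a constant times the weight it removes. The total weight removed is at most $\|w\|+O(L'+1)$. So Step 2 takes time $O(L)$.

(c) We first show, by induction on $\xi(S)$, how to compute in linear time a word $h$ and a multicurve $P$ from a finite list, such that $h(P)$ is maximal among the multicurves made of periodic curves of $f$.

If $f$ is pseudo-Anosov, take $P=\emptyset$. Otherwise run Step 2, which stops at $j=0$ when $f$ is periodic. We get a word $h_j$ and a test curve $\alpha$ fixed by $u_j$. By Proposition \ref{shorten}, we also get a word of length $O(L)$ for $u_j$ in generators of the stabilizer of $\alpha$.

The element $u_j^2$ preserves each of the one or two components $E$ of $S\setminus\alpha$. We regard $E$ as a punctured surface, and let $f_E$ be the class induced on it. Reidemeister-Schreier rewriting into a subgroup of finite index takes linear time, so we can compute a word of length $O(L)$ for $f_E$. The curves of $S$ disjoint and distinct from $\alpha$ are the curves of the components $E$. Such a curve is periodic for $u_j$ if and only if it is periodic for $f_E$.

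For each $E$ with $\xi(E)\geqslant1$, the induction hypothesis applied to $f_E$ gives $h_E$ and $P_E$. Rewrite $h_E=h'_Er_E$, where $h'_E$ is a word in generators of the subgroup fixing all punctures of $E$, and $r_E$ lies in a fixed finite transversal. Lift $h'_E$, letter by letter, to an element of $\M(S)$ supported in $E$. Let $h$ be the product of $h_j$ and these lifts, and let $P=\{\alpha\}\cup\bigcup_Er_E(P_E)$. This completes the induction.

Now put $f_1=h^{-1}f^{N_0}h$. The curves of $\CRS(f_1)$ are periodic and cross no periodic curve, so $\CRS(f_1)\subset P$ by maximality. For each $\beta\in P$, fix a curve $\beta^*$ which crosses $\beta$ and is disjoint from the other curves of $P$. If $\beta\in\CRS(f_1)$, then $f_1$ does not fix $\beta^*$. If $\beta\notin\CRS(f_1)$, then $\beta$ and $\beta^*$ lie in the same component of the complement of $\CRS(f_1)$. As $\beta$ is periodic, $f_1$ induces the identity on this component, and so it fixes $\beta^*$.

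Hence $M=\CRS(f_1)$ is the set of those $\beta\in P$ for which $f_1$ does not commute with the Dehn twist about $\beta^*$. It is found by boundedly many applications of (a), and $\CRS(f)=h(M)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $S$ be the sphere with $n+1$ punctures. Capping the boundary of the disk with a punctured disk maps $B_n$ onto the stabilizer of one puncture in $\M(S)$. The type and the canonical reduction system of $x$ are those of its image, to which we apply Theorem \ref{general}.

Rewrite the resulting word as $h=h'r$, where $h'$ is a word in the images of the braid generators and $r$ lies in a fixed finite transversal. Each of the finitely many multicurves $r(M)$ is the image of a family of round curves under a fixed braid $z$. Reading $h'$ as a braid word, we take $y=h'z$.
\end{proof}

The dependence on $L$ is now optimal, but the following problems are not solved here:
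\begin{itemize}
\item[(i)] obtain a linear bound whose constant is polynomial in $n$. Our tables come from K\"onig's lemma and are presumably enormous, so \cite{Baroni} remains the relevant result when $n$ is part of the input;
\item[(ii)] obtain a linear bound on a multitape Turing machine, where a long block cannot simply be moved in one step. In that model the bound of \cite{BellSchleimer} for the word problem is not superseded;
\item[(iii)] decide whether taut words can also be used to solve the conjugacy problem in linear time.
\end{itemize}

\end{document}
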